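\documentclass[a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[margin=3cm]{geometry}
\usepackage[colorlinks=true]{hyperref}
\numberwithin{equation}{section}
\newtheorem{thrm}{Theorem}[section]
\newtheorem{lem}[thrm]{Lemma}
\newtheorem{prop}[thrm]{Proposition}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\cL}{\mathcal L}
\newcommand{\cH}{\mathcal H}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\cX}{\mathcal X}
\newcommand{\xd}{\,\mathrm d}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title[The Swiss cheese problem]{The Swiss cheese problem for the Wiener sausage: uniqueness, limit shape and asymptotic behavior}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider the variational problems of van den Berg, Bolthausen and den Hollander for the volume of a Wiener sausage and for the intersection of two sausages. In every dimension $d\ge2$ we determine exactly when a minimizer exists, and we prove that it is always unique. We deduce that a sausage conditioned to have at most any given fraction of its expected volume has a deterministic limit shape. We also show that the rate functions are analytic except at one point, present only for $d\ge5$, and we compute their singularity at that point.
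\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The subject of this paper is the minimization problem
\begin{equation}\label{I}\tag{$I$}
I(\theta)=\inf\big\{T(\psi):\ \psi\in H^1(\R^d),\ M(\psi)=1,\ N(\psi)\ge\theta\big\},\qquad d\ge2,
\end{equation}
where functions are real-valued and
\[
T(\psi)=\int_{\R^d}|\nabla\psi|^2,\qquad M(\psi)=\int_{\R^d}\psi^2,\qquad N(\psi)=\int_{\R^d}G(\psi^2).
\]
The function $G$ is one of
\[
G_1(y)=y-1+e^{-y},\qquad G_2(y)=(1-e^{-y})^2,
\]
and the parameter satisfies $0<\theta<\omega^*:=\sup_{y>0}G(y)/y$. For $G_1$ we have $\omega^*=1$.

Problem \eqref{I} comes from probability. Let $\beta$ be a standard Brownian motion in $\R^d$. The Wiener sausage $W^a(t)$ is the $a$-neighborhood of $\beta([0,t])$. As $t\to\infty$, its expected volume is equivalent to
\[
m_t=\kappa_at\quad(d\ge3),\qquad m_t=2\pi t/\log t\quad(d=2),
\]
where $\kappa_a$ is the Newtonian capacity of the ball of radius $a$ \cite{Sp}. Put $\tau=t\,m_t^{-2/d}$. Van den Berg, Bolthausen and den Hollander \cite[Theorems 1--3]{BBH1} proved that, for $0<\theta<1$ and $G=G_1$,
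\begin{equation}\label{LD}
\lim_{t\to\infty}\frac1\tau\log\PP(E_t)=-\frac12I(\theta),\qquad E_t=\big\{|W^a(t)|\le(1-\theta)m_t\big\}.
\end{equation}
In their notation, $\chi(u)=I(1-u)$. They read this formula as saying that the conditioned sausage resembles a Swiss cheese: it covers a fraction $1-e^{-\psi(x)^2}$ of space near the point $m_t^{1/d}x$, where $\psi$ is a minimizer. In \cite{BBH2} they showed that large intersections of two independent sausages are governed by $\Theta_d(u)=u^{(d-2)/d}I(1/u)$, with $G=G_2$.

These two papers prove that minimizers exist for $d\le4$. For $d\ge5$ they show that minimizers exist for large $\theta$, while mass escapes to infinity for small $\theta$. Uniqueness was left open. So were the regularity of the rate function and the equality of the thresholds for existence and non-existence found in \cite{BBH1}. The Swiss cheese itself remained an interpretation of \eqref{LD}, rather than a theorem on the conditioned law.

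Later, Asselah and Schapira \cite{AS} showed that a transient random walk with a small range spends a positive fraction of its time in a region of the predicted volume. The work closest to ours is that of Erhard and Poisat \cite{EP}. For $d\ge3$ and deviations well below the mean, they obtained uniqueness of the minimizer and the convergence of the empirical measure of a skeleton of the conditioned walk. We know of no result which covers all deviations, or which identifies the limit of the sausage itself.

Our first result settles existence and uniqueness in all cases.

\begin{thrm}[Existence and uniqueness of the minimizer]\label{thm:unique}
Let $d\ge2$ and $G\in\{G_1,G_2\}$. There is $\theta_0\in[0,\omega^*)$, with $\theta_0=0$ for $d\le4$ and $\theta_0>0$ for $d\ge5$, such that the following holds for $0<\theta<\omega^*$.
\begin{itemize}
\item If the constraint $M=1$ is relaxed to $M\le1$, the infimum is still $I(\theta)$. It is attained at a function $\psi_\theta$ which is unique up to sign and translations. This function is positive, radial and decreasing, and $N(\psi_\theta)=\theta$.
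\item If $\theta\ge\theta_0$, then $M(\psi_\theta)=1$, so $\psi_\theta$ is the unique minimizer of \eqref{I}.
\item If $\theta<\theta_0$, then $M(\psi_\theta)=\theta/\theta_0$, problem \eqref{I} has no minimizer, and $I(\theta)=\nu\,\theta^{(d-2)/d}$ with a constant $\nu>0$.
\end{itemize}
The function $I$ is $C^1$ on $(0,\omega^*)$ and real-analytic on $(\theta_0,\omega^*)$.
\end{thrm}

With uniqueness in hand, we prove the Swiss cheese picture. Define the rescaled sausage and occupation measure
\[
S_t=m_t^{-1/d}\,W^a(t),\qquad \mu_t=\frac1t\int_0^t\delta_{m_t^{-1/d}\beta(s)}\xd s.
\]
Let $q_s$ be the density of $\beta(s)$. As the center of the sausage we take the maximum point $X_t$ of $\mu_t*q_1$, choosing the first one in lexicographic order if there are several.

\begin{thrm}[Limit shape]\label{thm:shape}
Let $d\ge2$, $a>0$, $0<\theta<1$ and $G=G_1$. For every $F\in C_c(\R^d)$, in probability under $\PP(\,\cdot\mid E_t)$ as $t\to\infty$,
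\[
\int F(x-X_t)\,\mu_t(\mathrm dx)\to\int F\,\psi_\theta^2,\qquad
\int_{S_t}F(x-X_t)\xd x\to\int F\,\big(1-e^{-\psi_\theta^2}\big).
\]
\end{thrm}

For $\theta\ge\theta_0$ the two limits have masses $1$ and $1-\theta$, so they account for all the time and all the volume. For $\theta<\theta_0$ the path spends exactly the fraction $\theta/\theta_0$ of its time in the cheese.

We next describe the two ends of the interval $(\theta_0,\omega^*)$. At $\theta_0$ there are three regimes, according to the dimension. At $\omega^*$ the behavior for $G_1$ is given in \cite{BBH1}, and for $G_2$ the order of magnitude is given in \cite{BBH2}.

\begin{thrm}[Behavior at the endpoints]\label{thm:ends}\leavevmode
\begin{itemize}
\item Let $d\ge5$ and $G\in\{G_1,G_2\}$. There is $C>0$ such that, as $\theta\downarrow\theta_0$,
\[
I(\theta)-\nu\,\theta^{\frac{d-2}d}\sim C\begin{cases}(\theta-\theta_0)^3,&d=5,\\ (\theta-\theta_0)^2/|\log(\theta-\theta_0)|,&d=6,\\ (\theta-\theta_0)^2,&d\ge7.\end{cases}
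\]
\item Let $d\ge2$ and $G=G_2$. Let $y_*>0$ solve $e^{y_*}=1+2y_*$, and let $P$ be the perimeter of a ball of volume $1/y_*$. Then
\[
\lim_{\theta\uparrow\omega^*}(\omega^*-\theta)I(\theta)=(\sigma P)^2,\qquad \sigma=\int_0^{\sqrt{y_*}}\sqrt{\omega^*s^2-G(s^2)}\xd s.
\]
\end{itemize}
\end{thrm}

Our last result concerns convexity, and the penalized problem
\begin{equation}\label{pen}
\inf\Big\{T(\psi)+\lambda\int_{\R^d}(1-e^{-\psi^2}):\ \psi\in H^1(\R^d),\ M(\psi)=1\Big\},
\end{equation}
which describes Brownian survival in a critically scaled Poissonian potential \cite{MW}.

\begin{thrm}[Convexity]\label{thm:convex}
Let $G=G_1$ and $\lambda_c=\inf_\theta I(\theta)/\theta$. On $(\theta_0,1)$, $\log I$ is a strictly convex function of $\log\theta$. If $d=2$, then $I$ is strictly convex on $(0,1)$. Problem \eqref{pen} has a minimizer if and only if $\lambda>\lambda_c$ when $d=2$, and if and only if $\lambda\ge\lambda_c$ when $d\ge3$. This minimizer is unique up to sign and translations.
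\end{thrm}

We do not decide whether $I$ has a single inflection point for $d\ge3$, and we prove the limit shape only for one sausage.

Our approach is modeled on the study of a quasi-linear equation for nucleons by Bahhi, Lampart and Rota Nodari \cite{BLR}. In terms of the covered fraction $\varphi^2=1-e^{-\psi^2}$,
\[
T(\psi)=\int_{\R^d}\frac{\varphi^2\,|\nabla\varphi|^2}{(1-\varphi^2)^2\,|\log(1-\varphi^2)|},\qquad \int_{\R^d}G_2(\psi^2)=\int_{\R^d}\varphi^4,
\]
so that, as in their model, the kinetic energy is singular at the saturation value $\varphi=1$. Their method is to work in the variable which makes this energy flat, to apply the criterion of Lewin and Rota Nodari \cite{LR} to the resulting semi-linear equations, and to follow the branch of solutions to both of its ends. Here the flat variable is $\psi$, and their sub-critical, critical and super-critical cases become $d\le3$, $d=4$ and $d\ge5$.

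Uniqueness for the equation does not by itself give uniqueness for \eqref{I}, because the Lagrange multipliers of a minimizer are unknown. We argue in the opposite direction. Each point of the branch is the only optimizer of a sharp inequality, and is therefore the only minimizer for one value of $\theta$. It then suffices to find which values are reached. The other main ingredient is a martingale estimate for the local density of the sausage.

Section \ref{sec:unique} contains the proof of Theorem \ref{thm:unique}, and Section \ref{sec:shape} that of Theorem \ref{thm:shape}. The endpoints are treated in Section \ref{sec:ends}, and convexity in Section \ref{sec:convex}.

\section{Existence, uniqueness and non-degeneracy of the optimal profile}\label{sec:unique}

\subsection{Properties of the non-linearity}

Let $h=G'$. We shall study the equations
\begin{equation}\label{SL}\tag{SL}
-\Delta\phi=f_\omega(\phi),\qquad f_\omega(s)=\big(h(s^2)-\omega\big)s,\qquad 0\le\omega<\omega^*.
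\end{equation}
We write $V_\omega=N-\omega M$ and, for $d\ge3$, $\alpha=d/(d-2)$. A \emph{dilate} of $\psi$ is a function $\psi(\cdot/l)$ with $l>0$. Dilation multiplies $M$ and $N$ by $l^d$, and $T$ by $l^{d-2}$.

\begin{prop}\label{prop:h}
Let $p(y)=2yh'(y)/h(y)$. For $y>0$:
\begin{enumerate}[label=\alph*)]
\item $0<h(y)\le\min\{1,2y\}$, $G(y)\le\min\{y,y^2\}$ and $|yh'(y)|\le C\min\{1,y\}$;
\item $p$ is strictly decreasing, and $p(0^+)=2$;
\item $yh(y)<2G(y)$.
\end{enumerate}
\end{prop}

\begin{proof}
For $G_1$ we have $h=1-e^{-y}$ and $p=2y/(e^y-1)$. For $G_2$ we have $h=2e^{-y}(1-e^{-y})$ and $p=2y/(e^y-1)-2y$. This gives a) and b). Since $p<2$, the ratio $h(y)/y$ is strictly decreasing, and c) follows by integration.
\end{proof}

By a), the functional $N$ is $C^2$ on $H^1(\R^d)$. It is weakly continuous on $H^1_{\rm rad}$ by the compactness lemma of Strauss \cite{St}.

\subsection{The branch of positive solutions}

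We use the following criterion.

\begin{thrm}[{\cite[Theorem 1]{LR}}]\label{thm:LR}
Let $d\ge2$, $0<s_1<s_2$ and $f\in C^1([0,s_2])$. Assume that $f$ vanishes at $0,s_1,s_2$, is negative on $(0,s_1)$ and positive on $(s_1,s_2)$, with $f'(0)<0<f'(s_1)$ and $f'(s_2)\le0$. Assume that, for each $\lambda>1$, the function $sf'(s)-\lambda f(s)$ has exactly one zero in $(0,s_2)$, and that this zero lies in $(s_1,s_2)$. Then $-\Delta\phi=f(\phi)$ has at most one positive radial solution with $\|\phi\|_\infty<s_2$ and $\phi,\phi'\to0$ at infinity. For this solution, $\ker(\Delta+f'(\phi))$ is spanned by $\partial_1\phi,\dots,\partial_d\phi$.
\end{thrm}

\begin{prop}[Existence, uniqueness and non-degeneracy]\label{prop:branch}
For $0<\omega<\omega^*$, equation \eqref{SL} has a positive solution $\phi_\omega\in H^1(\R^d)$, unique up to translations. It is radial and strictly decreasing, and $\omega\mapsto\phi_\omega$ is real-analytic with values in $H^2$. Moreover, there is $A(\omega)>0$ such that, for all $\psi\in H^1\setminus\{0\}$,
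\begin{align}
V_\omega(\psi)&\le A(\omega)\,T(\psi)^\alpha&&\text{if }d\ge3,\label{ineq3}\\
T(\psi)&\ge T(\phi_\omega)&&\text{if }d=2\text{ and }V_\omega(\psi)\ge0.\label{ineq2}
\end{align}
Equality holds exactly for the dilates of $\phi_\omega$, up to sign and translations.
\end{prop}

\begin{proof}
\emph{Uniqueness.} A positive $H^1$ solution $\phi$ is smooth and decays exponentially with its derivatives. After a translation it is radial, with $\phi'<0$ for $r>0$ \cite{GNN}. At its maximum $f_\omega(\phi(0))\ge0$, and equality would make $\phi$ constant. Hence $h(\phi(0)^2)>\omega$.

Given two such solutions, choose $Y$ larger than the squares of their maxima. Replace $h$ by $\tilde h(y)=h(y)\exp(-(y-Y)_+^2)$, and call $f$ the new non-linearity. Both functions still solve the equation. The function $\tilde p=2y\tilde h'/\tilde h$ decreases strictly from $2$ to $-\infty$. Let $y_1$ be its zero. Then $\tilde h$ increases on $(0,y_1)$ and decreases to $0$ afterwards. So $f$ has exactly two positive zeros $s_1<\sqrt{y_1}<s_2$, they are simple, and both maxima lie between them. With $y=s^2$,
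\[
sf'(s)-\lambda f(s)=s\big[\tilde p\,\tilde h-(\lambda-1)(\tilde h-\omega)\big](y).
\]
This is positive on $(0,s_1]$ and negative on $[\sqrt{y_1},s_2)$. In between, $\tilde p\cdot\tilde h/(\tilde h-\omega)$ is a product of two positive, strictly decreasing functions, and it goes from $+\infty$ to $0$. Theorem \ref{thm:LR} applies. The two solutions coincide, and the linearized operator has no radial kernel.

\emph{Existence and the inequalities.} We follow \cite{BL,BGK}. Since $\omega<\omega^*$, a function equal to a suitable constant on a large ball has $V_\omega>0$.

For $d\ge3$, let $A(\omega)=\sup\{V_\omega:T\le1\}>0$. Dilation gives \eqref{ineq3}. By the Sobolev inequality $N\le\frac\omega2M+CT^\alpha$, so maximizing sequences are bounded in $H^1$. Rearrangement and the weak continuity of $N$ give a maximizer.

For $d=2$, we minimize $T$ on $\{\psi\ne0:V_\omega(\psi)\ge0\}$. A minimizing sequence can be taken radial with $M=1$. A weak limit has $N\ge\omega$ and $M\le1$, and is a minimizer.

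In both cases, let $\psi$ be any optimizer. We have $f_\omega(\psi)\not\equiv0$, since a non-zero $H^1$ function cannot take only finitely many values. The Lagrange multiplier rule gives $-\Delta\psi=cf_\omega(\psi)$ with $c>0$. The same holds for $|\psi|$, which is therefore positive by the maximum principle. Thus $\pm\psi$ is a dilate of a positive solution of \eqref{SL}.

\emph{Analyticity.} Fix $k>d/2+2$. The map $(\omega,v)\mapsto v-(-\Delta+\omega)^{-1}(h(v^2)v)$ is analytic on $(0,\infty)\times H^k_{\rm rad}$, because $h$ is entire and $H^k$ is an algebra. At $(\omega,\phi_\omega)$ its differential in $v$ is an injective compact perturbation of the identity. The implicit function theorem gives a local analytic branch of solutions $v$. Their negative parts are uniformly small, so $h(v^2)<\omega$ where $v<0$, and testing the equation with $v_-$ gives $v_-=0$. By uniqueness, this branch is $\omega\mapsto\phi_\omega$.
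\end{proof}

When $\omega$ is fixed we write $\phi=\phi_\omega$, $f=f_\omega(\phi)$, $w=\partial_\omega\phi_\omega$, $T=T(\phi)$ and $M=M(\phi)$. Primes on $T$ and $M$ denote derivatives in $\omega$. Let $\cL=-\Delta-f_\omega'(\phi)$, with quadratic form $Q$. Direct differentiation gives
\begin{equation}\label{Lid}
\cL w=-\phi,\qquad \cL(x\cdot\nabla\phi)=2f,\qquad \cL\phi=-(ph)(\phi^2)\,\phi .
\end{equation}
The function $\phi$ minimizes the Dirichlet integral on its level set of $V_\omega$. The second-order condition reads
\begin{equation}\label{Morse}
\int f\eta=0\quad\Longrightarrow\quad Q(\eta)\ge0,\ \text{ with equality only if }\cL\eta\in\R f.
\end{equation}

\begin{lem}\label{lem:theta}
The function $\vartheta(\omega)=N(\phi_\omega)/M(\phi_\omega)$ satisfies $\vartheta'>0$, and $\vartheta(\omega)\to\omega^*$ as $\omega\to\omega^*$. If $u_\omega$ is the dilate of $\phi_\omega$ of mass one, then
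\begin{equation}\label{dT}
\vartheta=\omega+\frac{d-2}d\,\frac TM,\qquad T(u_\omega)=TM^{-\frac{d-2}d},\qquad \frac{\mathrm d}{\mathrm d\omega}T(u_\omega)=M^{2/d}\vartheta'.
\end{equation}
\end{lem}

\begin{proof}
The first formula is the Pohozaev identity. It gives $\omega\le\vartheta\le\omega^*$, and $\vartheta=\omega$ if $d=2$. By \eqref{Lid},
\[
T'=2\int fw=-\int\phi\;x\cdot\nabla\phi=\frac d2M,\qquad\text{so that}\qquad \vartheta'=\frac d2-\frac{d-2}d\,\frac{TM'}{M^2}.
\]
This proves \eqref{dT}. Let $d\ge3$. Since $\int f\,x\cdot\nabla\phi=-\frac{d-2}2T$, the function
\[
\eta=w+c\,x\cdot\nabla\phi,\qquad c=\frac{dM}{2(d-2)T},
\]
satisfies $\int f\eta=0$. Also $\cL\eta=-\phi+2cf$ is not a multiple of $f$, because $h(\phi^2)$ is not constant. By \eqref{Morse},
\[
0<Q(\eta)=-\int\phi\eta=-\frac{M'}2+\frac{cd}2M=cM\vartheta'.\qedhere
\]
\end{proof}

Upper bounds on $M'$ obtained in this way from the Morse index appear in \cite{KOPV,LR}. We now define
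\[
\theta_0=\lim_{\omega\downarrow0}\vartheta(\omega).
\]

\subsection{The sub-critical and critical cases}

\begin{lem}\label{lem:low}
If $d\le4$, then $\theta_0=0$.
\end{lem}

\begin{proof}
For $d=2$ we have $\vartheta=\omega$. Let $d\in\{3,4\}$ and suppose that $\theta_0>0$. By \eqref{dT}, $u_\omega$ is bounded in $H^1_{\rm rad}$ as $\omega\downarrow0$. A weak limit $v$ satisfies $N(v)=\theta_0$, and
\[
\lim_{\omega\downarrow0}A(\omega)=\lim_{\omega\downarrow0}\frac{\vartheta(\omega)-\omega}{T(u_\omega)^\alpha}\le\frac{N(v)}{T(v)^\alpha}.
\]
By \eqref{ineq3}, $v$ maximizes $N/T^\alpha$. Differentiating along $c\mapsto cv$ gives $\int v^2h(v^2)=\alpha\int G(v^2)$. Since $\alpha\ge2$, this contradicts Proposition \ref{prop:h} c).
\end{proof}

\subsection{The super-critical case}

Let $d\ge5$. We work in $\cH=\dot H^1_{\rm rad}(\R^d)$, with norm $\|\eta\|=\|\nabla\eta\|_{L^2}$ and scalar product $(\cdot,\cdot)$. We have $2<2\alpha<4$. Hence $|f_0'(s)|\le C|s|^{2\alpha-2}$, and $G(s^2)=o(|s|^{2\alpha})$ both at $0$ and at infinity. So $N$ is $C^2$ and weakly continuous on $\cH$ \cite{St,BL}. By rearrangement, $A(0)=\sup_{\dot H^1}N/T^\alpha$ is attained at a non-negative function $\phi\in\cH$. After a dilation, $\phi$ solves \eqref{SL} with $\omega=0$. It is then smooth and positive, and
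\[
r^{d-1}\phi'(r)=-\int_0^rs^{d-1}f_0(\phi(s))\xd s<0.
\]

The radial lemma gives $\phi\le Cr^{-b}$ with $b=(d-2)/2>1$. Since $f_0(\phi)\le2\phi^3$, the last formula improves $b$ to $3b-2$ as long as $3b<d$. After finitely many steps we reach $3b>d$, lowering $b$ slightly if $3b=d$. Therefore $f_0(\phi)\in L^1$, and $\phi^{(j)}=O(r^{2-d-j})$ for $j=0,1,2$. In particular $\phi\in L^2$ and $x\cdot\nabla\phi\in\cH$.

We keep the notation $f,\cL,Q$ for $\omega=0$. The last two identities in \eqref{Lid} remain true, and so does \eqref{Morse}. Let
\[
\cZ=\Big\{\eta\in\cH:\int f\eta=0\Big\}=\{\eta\in\cH:(\phi,\eta)=0\}.
\]

\begin{lem}[Non-degeneracy]\label{lem:coercive}
The form $Q$ is coercive on $\cZ$. There are $c,\delta>0$ such that, for $\eta\in\cH$,
\begin{equation}\label{strict}
N(\phi+\eta)\le N(\phi)-c\|\eta\|^2\qquad\text{if }\|\eta\|\le\delta\text{ and }T(\phi+\eta)\le T(\phi).
\end{equation}
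\end{lem}

\begin{proof}
We use a nodal argument in the spirit of \cite{CGNT}. The form $Q$ is a compact perturbation of $\|\cdot\|^2$, so it suffices to exclude a non-zero $\eta\in\cZ$ with $Q(\eta)=0$. Any such function satisfies $\cL\eta=c'f$, and pairing with $x\cdot\nabla\phi$ gives $c'=0$. Thus $\cL\eta=0$. Pairing with $\phi$ now gives $\int p(\phi^2)f\eta=0$.

Since $f>0$ and $p(\phi^2)$ is strictly monotone in $r$, the two relations $\int f\eta=\int p(\phi^2)f\eta=0$ force $\eta$ to change sign at two radii $r_1<r_2$ at least. The form $Q$ vanishes on the span of $\eta\mathbf 1_{\{r<r_1\}}$ and $\eta\mathbf 1_{\{r_1<r<r_2\}}$, and this span contains a non-zero element of $\cZ$. By the above, this element is in the kernel of $\cL$. It vanishes for $r>r_2$, which contradicts uniqueness for the radial differential equation.

For \eqref{strict}, let $D=T(\phi)-T(\phi+\eta)=-2(\phi,\eta)-\|\eta\|^2\ge0$. Taylor's formula gives
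\begin{equation}\label{Taylor}
N(\phi)-N(\phi+\eta)=D+Q(\eta)+o(\|\eta\|^2).
\end{equation}
By coercivity, $Q(\eta)\ge2c\|\eta\|^2-C(\phi,\eta)^2\ge2c\|\eta\|^2-C(D^2+\|\eta\|^4)$. Since $D=O(\|\eta\|)$, the claim follows.
\end{proof}

Uniqueness theorems for equations with $\omega=0$ are available, such as the one of Tang \cite{Ta} used in \cite{BLR}. We deduce what we need directly from the case $\omega>0$.

\begin{prop}\label{prop:zero}
Let $d\ge5$. Inequality \eqref{ineq3} holds for $\omega=0$, with equality exactly for the dilates of one function $\phi_0\in H^1$, up to sign and translations. If $v_\omega$ is the dilate of $\phi_\omega$ with $T(v_\omega)=T(\phi_0)$, then $v_\omega\to\phi_0$ in $H^1$ as $\omega\downarrow0$. In particular $\theta_0=N(\phi_0)/M(\phi_0)>0$.
\end{prop}

\begin{proof}
Let $\phi$ be any radial optimizer as above. The functional $V_\omega$, with values in $[-\infty,\infty)$, is weakly upper semi-continuous on the weakly compact set
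\[
\{v\in\cH:\ v\ge0,\ T(v)\le T(\phi),\ \|v-\phi\|\le\delta\}.
\]
Let $v_\omega$ be a maximizer. From $V_\omega(v_\omega)\ge V_\omega(\phi)$ and \eqref{strict} we get
\[
c\|v_\omega-\phi\|^2+\omega M(v_\omega)\le\omega M(\phi).
\]
Hence $v_\omega\to\phi$ in $\cH$. The convergence also holds in $L^2$, because $M(v_\omega)\le M(\phi)$.

The map $v\mapsto|v|$ is continuous on $\cH$ and preserves $T$ and $V_\omega$. So, for small $\omega$, $v_\omega$ is a local maximizer of $V_\omega$ on $\{v\in H^1_{\rm rad}:T(v)\le T(\phi)\}$. As $f_\omega(v_\omega)\not\equiv0$, the constraint is active and its multiplier is positive. By Proposition \ref{prop:branch}, $v_\omega$ is the dilate of $\phi_\omega$ with $T(v_\omega)=T(\phi)$. Thus $\phi$ is determined, up to dilation, by the branch $(\phi_\omega)$. We call it $\phi_0$.

Finally, an arbitrary optimizer has constant sign, as in Proposition \ref{prop:branch}. Its rearrangement is an optimizer with the same Dirichlet integral, hence a dilate of $\phi_0$. Since $\phi_0'<0$ for $r>0$, the equality case of the P\'olya--Szeg\H o inequality \cite{BZ} shows that the optimizer is radial about some point.
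\end{proof}

\subsection{Proof of Theorem \ref{thm:unique}}

By Lemma \ref{lem:theta}, $\vartheta$ is an analytic diffeomorphism from $(0,\omega^*)$ onto $(\theta_0,\omega^*)$. For $\theta>\theta_0$ we set $\omega=\vartheta^{-1}(\theta)$ and $\psi_\theta=u_\omega$. For $0<\theta\le\theta_0$, which requires $d\ge5$, we set $\omega=0$ and let $\psi_\theta$ be the dilate of $\phi_0$ of mass $\theta/\theta_0$. In both cases
\[
N(\psi_\theta)=\theta,\qquad V_\omega(\psi_\theta)=\theta-\omega.
\]
In view of Section \ref{sec:shape}, we allow competitors made of several pieces.

\begin{prop}\label{prop:family}
Let $(\psi_j)$ be a finite or countable family in $H^1\setminus\{0\}$ such that
\[
\sum_jM(\psi_j)\le1,\qquad\sum_jN(\psi_j)\ge\theta,\qquad\sum_jT(\psi_j)\le T(\psi_\theta).
\]
Then the family has exactly one member, which is $\psi_\theta$ up to sign and translation.
\end{prop}

\begin{proof}
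We have $\sum_jV_\omega(\psi_j)\ge\theta-\omega$. If $d\ge3$, then \eqref{ineq3} gives
\[
\theta-\omega\le A(\omega)\sum_jT(\psi_j)^\alpha\le A(\omega)\Big(\sum_jT(\psi_j)\Big)^\alpha\le A(\omega)T(\psi_\theta)^\alpha=\theta-\omega.
\]
Since $\alpha>1$, there is only one member. It is an optimizer of \eqref{ineq3} with the same Dirichlet integral as $\psi_\theta$, and this fixes the dilation.

If $d=2$, then $\theta=\omega$, so $V_\omega(\psi_j)\ge0$ for some $j$. By \eqref{ineq2} there is no other member, and $\psi_j$ is a dilate of $\phi_\omega$. Then $\theta\le N(\psi_j)=\theta M(\psi_j)$ forces $M(\psi_j)=1$.
\end{proof}

So $\psi_\theta$ is the unique minimizer of the relaxed problem, and of \eqref{I} when $\theta\ge\theta_0$.

Let $\theta<\theta_0$. Choose $\eta$ with mass $1-\theta/\theta_0$ and with $T(\eta)$ arbitrarily small. The function $(\psi_\theta^2+\eta^2)^{1/2}$ is admissible in \eqref{I}, because $G$ is increasing, and its Dirichlet integral is at most $T(\psi_\theta)+T(\eta)$. Hence $I(\theta)=T(\psi_\theta)=(\theta/A(0))^{1/\alpha}$. By Proposition \ref{prop:family}, this value is not attained with $M=1$.

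On $(\theta_0,\omega^*)$ the function $I$ is analytic, and \eqref{dT} gives
\begin{equation}\label{Iprime}
I(\theta)=T(\phi_\omega)M(\phi_\omega)^{-\frac{d-2}d},\qquad I'(\theta)=M(\phi_\omega)^{2/d}.
\end{equation}
For $d\ge5$ it follows that $I'(\theta)=I(\theta)/(\alpha(\theta-\omega))$, and this also holds for $\theta<\theta_0$, where $\omega=0$. By Proposition \ref{prop:zero}, $I$ is continuous at $\theta_0$. It is therefore $C^1$ there. \qed

\section{On the limit $t\to\infty$, proof of Theorem \ref{thm:shape}}\label{sec:shape}

In this section $G=G_1$. The process $b_s=m_t^{-1/d}\beta(m_t^{2/d}s)$ is a standard Brownian motion, with filtration $(\mathcal F_s)$. Let $S[s,s']$ be the neighborhood of $b([s,s'])$ of radius $am_t^{-1/d}$. Then $S_t=S[0,\tau]$ and $\mu_t=\frac1\tau\int_0^\tau\delta_{b_s}\xd s$.

\subsection{The local density of the sausage}

We need the classical asymptotics for hitting small balls \cite{Sp,LG}. In our scaling they state that, for fixed $\eps>0$ and $x\ne0$, as $t\to\infty$,
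\begin{equation}\label{hit}
\tau\,\PP(x\in S[0,\eps])\to\int_0^\eps q_s(x)\xd s,\qquad \tau\,\E|S[0,\eps]|\to\eps.
\end{equation}
The first limit is locally uniform in $x\ne0$, since the probability is monotone in $|x|$. Ordering two points by the times at which they are covered, and applying the strong Markov property at the first of these times, we also get, for large $t$,
\begin{equation}\label{second}
\E|S[0,\eps]|^2\le2\big(\E|S[0,\eps]|\big)^2\le3\eps^2/\tau^2.
\end{equation}

For $0<\eta<1/4$, an \emph{$\eta$-kernel} is a continuous function $g\ge0$, supported in $\{|x|\le\eta\}$, with $1-\eta\le\int g\le1$. We put $N_g(\mu)=\int G(\mu*g)$.

In \cite{BBH1} the volume is compared with a functional of an empirical measure by conditioning on a skeleton of the path. The next lemma is a local and one-sided version of that comparison.

\begin{lem}\label{lem:cover}
Let $0<\eta<1/4$ and $R>0$. There are an $\eta$-kernel $g$ and a partition of $\R^d$ into congruent cubes of diameter at most $\eta$ with the following property. Let $\rho$ be equal to $|S_t\cap K|/|K|$ on each cube $K$. For large $t$, the inequality
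\begin{equation}\label{cover}
\int_{\R^d}\Big(\big|\rho-1+e^{-\mu_t*g}\big|-2\eta\Big)_+\le N_g(\mu_t)-\theta+12\eta
\end{equation}
holds on $E_t$, outside an event of probability at most $e^{-R\tau}$.
\end{lem}

\begin{proof}
\emph{Step 1: choice of the kernel.} Take $\eps$ so small that $\eta^4/(6\eps)>R$ and that the probability density $g_\eps=\frac1\eps\int_0^\eps q_s\xd s$ gives mass more than $1-\eta/2$ to $\{|x|<\eta\}$. Choose an $\eta$-kernel $g\le(1-\eta/4)g_\eps$ which vanishes near the origin. By \eqref{hit}, if the cubes are small enough and $t$ is large, then
\begin{equation}\label{kernel}
\PP(x'-z\in S[0,\eps])\ge\frac\eps\tau\,g(x-z),\qquad |g(x-z)-g(x'-z)|\le\eta,
\end{equation}
for all $z$ and all $x,x'$ in a common cube. Let $\ell$ be the average of $\mu_t*g$ on each cube. Then $|\ell-\mu_t*g|\le\eta$ and $\int\ell\le1$.

\emph{Step 2: a martingale estimate.} Fix a deterministic union of cubes $\Sigma$. We claim that, outside an event of probability at most $\exp(-\eta^4\tau/(6\eps))$,
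\begin{equation}\label{claim}
\rho\le1-\eta\ \text{ on }\Sigma\quad\Longrightarrow\quad\int_\Sigma\log\frac1{1-\rho}\ge\int_\Sigma\ell-2\eta.
\end{equation}
Let $\rho_s$ be defined like $\rho$, with $S[0,s]$ in place of $S_t$, and put
\[
D_s=\int_{\Sigma\cap\{\rho_s\le1-\eta\}}\frac{\rho_{s+\eps}-\rho_s}{1-\rho_s}\xd x.
\]
We have $0\le D_s\le|S[s,s+\eps]|/\eta$. In a cube $K$, the part not covered at time $s$ has volume $(1-\rho_s)|K|$. So the Markov property, \eqref{kernel} and \eqref{second} give
\begin{equation}\label{drift}
\E[D_s\mid\mathcal F_s]\ge\frac\eps\tau\int_{\Sigma\cap\{\rho_s\le1-\eta\}}g(x-b_s)\xd x,\qquad \E[D_s^2\mid\mathcal F_s]\le\frac{3\eps^2}{\eta^2\tau^2}.
\end{equation}

For $0\le r<\eps$, let $Z_r$ be the sum of $\E[D_s\mid\mathcal F_s]-D_s$ over the times $s\in\{r,r+\eps,r+2\eps,\dots\}$ with $s\le\tau-\eps$. There are at most $\tau/\eps$ terms, and $D_s$ is $\mathcal F_{s+\eps}$-measurable. Using $e^{-z}\le1-z+z^2/2$ for $z\ge0$ and conditioning successively, we find
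\[
\E\,e^{\lambda Z_r}\le\exp\Big(\frac{3\lambda^2\eps}{2\eta^2\tau}\Big),\qquad\lambda>0.
\]
By Jensen's inequality, the same bound holds for $Z=\frac1\eps\int_0^\eps Z_r\xd r$. Optimizing in $\lambda$ gives $\PP(Z>\eta)\le\exp(-\eta^4\tau/(6\eps))$.

Suppose that $Z\le\eta$ and that $\rho\le1-\eta$ on $\Sigma$. Then $\rho_s\le1-\eta$ on $\Sigma$ for all $s\le\tau$. Since
\[
\frac{\rho_{s+\eps}-\rho_s}{1-\rho_s}\le\log\frac{1-\rho_s}{1-\rho_{s+\eps}},
\]
the sum of the $D_s$ in each $Z_r$ is at most $\int_\Sigma\log\frac1{1-\rho}$. On the other hand, by \eqref{drift},
\[
\frac1\eps\int_0^{\tau-\eps}\E[D_s\mid\mathcal F_s]\xd s\ge\int_\Sigma\mu_t*g-\frac\eps\tau\ge\int_\Sigma\ell-\eta.
\]
This proves \eqref{claim}.

\emph{Step 3: a union bound.} Let $H$ be the union of the cubes on which $\rho>\eta$ or $\ell>\eta$. On $E_t$ we have $\int\rho\le1$. So $H$ consists of at most $n_0=2/(\eta|K|)$ cubes, a number independent of $t$. These cubes lie in $\{|x|\le\tau^2\}$, except on an event of probability $O(e^{-c\tau^3})$. The number of unions of at most $n_0$ cubes in this ball is polynomial in $\tau$. Hence, outside an event of probability at most $e^{-R\tau}$, \eqref{claim} holds for all these unions and for their complements.

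Put $\Delta_0=\rho-1+e^{-\ell}$. We first apply \eqref{claim} to $\Sigma=H\cap\{\Delta_0<0,\ \rho\le1-\eta\}$. On this set $-\Delta_0\le\ell-\log\frac1{1-\rho}$, so it contributes at most $2\eta$ to $\int_H(\Delta_0)_-$. The set $\{\rho>1-\eta\}$ has volume at most $2$, and $-\Delta_0\le\eta$ there. Thus $\int_H(\Delta_0)_-\le4\eta$.

We next apply \eqref{claim} to $\Sigma=H^c$. There $\rho\ge(1-\eta)\log\frac1{1-\rho}$, so $\int_{H^c}\rho\ge\int_{H^c}\ell-3\eta$, and hence $\int_{H^c}\Delta_0\ge-3\eta$. Altogether,
\[
\int_H|\Delta_0|\le\int_{\R^d}\Delta_0+11\eta=|S_t|-\int(1-e^{-\ell})+11\eta.
\]
Outside $H$ we have $|\Delta_0|\le\eta$, so the left side of \eqref{cover} is at most $\int_H|\Delta_0|$. Finally $|S_t|\le1-\theta$ on $E_t$ and, by concavity,
\[
\int(1-e^{-\ell})\ge\int(1-e^{-\mu_t*g})=\int g-N_g(\mu_t)\ge1-\eta-N_g(\mu_t).\qedhere
\]
\end{proof}

\subsection{Convergence of the occupation measure}

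As in \cite{EP}, we deal with translations by using the compactification of Mukherjee and Varadhan. Let $\cX$ be the set of empty, finite or countable unordered families $\xi=(\xi_j)$ of non-zero measures on $\R^d$, each taken modulo translations, with total mass at most one. A \emph{test function} is a continuous function $\Phi(x_1,\dots,x_k)$, $k\ge2$, which is invariant under common translations and tends to zero as $\max|x_i-x_j|\to\infty$. A sequence converges in $\cX$ when $\sum_j\int\Phi\xd\xi_j^{\otimes k}$ converges for every test function.

If $\xi_j=\psi_j^2\,\mathrm dx$ with $0\le\psi_j\in H^1$ for all $j$, we put $T(\xi)=\sum_jT(\psi_j)$ and $N(\xi)=\sum_jN(\psi_j)$. Otherwise $T(\xi)=\infty$.

\begin{thrm}[{\cite{MV}}]\label{thm:MV}
The test functions separate the points of $\cX$, and $\cX$ is a compact metric space. The functional $T$ is lower semi-continuous on $\cX$. For every closed set $\mathcal C\subset\cX$,
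\[
\limsup_{\tau\to\infty}\frac1\tau\log\PP\Big(\frac1\tau\int_0^\tau\delta_{b_s}\xd s\in\mathcal C\Big)\le-\frac12\inf_{\mathcal C}T.
\]
\end{thrm}

Let $\xi_*\in\cX$ be the family whose only member is $\psi_\theta^2\,\mathrm dx$.

\begin{prop}\label{prop:occ}
Under $\PP(\,\cdot\mid E_t)$, $\mu_t$ converges to $\xi_*$ in $\cX$, in probability.
\end{prop}

\begin{proof}
For an $\eta$-kernel $g$, set $N_g(\xi)=\sum_jN_g(\xi_j)$. We have $G(y)=\sum_{k\ge2}(-y)^k/k!$. The quantity $\sum_j\int(\xi_j*g)^k$ is given by the test function $\int\prod_ig(z-x_i)\xd z$, and it is at most $\|g\|_\infty^{k-1}$. So $N_g$ is continuous on $\cX$.

The function $G$ is convex and $1$-Lipschitz, with $G(0)=0$. Hence, if $T(\xi)<\infty$,
\begin{equation}\label{NNg}
0\le N(\xi)-N_g(\xi)\le\sum_j\|\psi_j^2-\psi_j^2*g\|_{L^1}\le\eta\big(1+2\sqrt{T(\xi)}\big).
\end{equation}
It follows that $N$ is continuous on the sublevel sets of $T$, which are compact.

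Let $\mathcal U$ be an open neighborhood of $\xi_*$. By compactness and Proposition \ref{prop:family}, there is $\eta>0$ such that every $\xi$ with $T(\xi)\le I(\theta)+\eta$ and $N(\xi)\ge\theta-12\eta$ lies in $\mathcal U$. Apply Lemma \ref{lem:cover} with this $\eta$ and $R=I(\theta)$. The left side of \eqref{cover} is non-negative, so
\[
\PP(E_t,\ \mu_t\notin\mathcal U)\le e^{-R\tau}+\PP(\mu_t\in\mathcal C),\qquad\mathcal C=\{N_g\ge\theta-12\eta\}\setminus\mathcal U.
\]
The set $\mathcal C$ is closed, and $T\ge I(\theta)+\eta$ on it by \eqref{NNg}. Theorem \ref{thm:MV} and \eqref{LD} show that the right side is $o(\PP(E_t))$.
\end{proof}

\begin{lem}\label{lem:center}
Let $\mu^n$ be probability measures which converge to $\xi_*$ in $\cX$, and assume that $\mu^n*q_1$ is maximal at the origin. Then $\mu^n\to\psi_\theta^2\,\mathrm dx$ vaguely.
\end{lem}

\begin{proof}
Let $\mu$ be the vague limit of a subsequence. Then $\mu*q_1$ is maximal at the origin. Moreover $\mu\ne0$, since
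\[
\mu^n*q_1(0)\ge\int(\mu^n*q_1)^2\to\int(\psi_\theta^2*q_1)^2>0.
\]
Choose $R_n\to\infty$ so slowly that the restriction of $\mu^n$ to $\{|x|\le R_n\}$ converges weakly to $\mu$. Applying compactness to the normalized remainders, we may assume that the remainders converge in $\cX$ to a family $\xi'$ of total mass at most $1-\mu(\R^d)$. In the integral of a test function, the terms which involve both parts tend to zero. So $\xi_*$ is obtained by adding $\mu$ to the family $\xi'$, and $\mu$ is a translate of $\psi_\theta^2\,\mathrm dx$. The function $\psi_\theta^2*q_1$ is radial and strictly decreasing, so the translation is zero.
\end{proof}

\subsection{Proof of Theorem \ref{thm:shape}}

The first limit follows from Proposition \ref{prop:occ} and Lemma \ref{lem:center}.

For the second, fix $\eta$ and apply Lemma \ref{lem:cover} with $R=I(\theta)$. Its exceptional event has conditional probability tending to zero. By Proposition \ref{prop:occ} and \eqref{NNg}, $N_g(\mu_t)\to N_g(\xi_*)\le\theta$ in conditional probability. So the left side of \eqref{cover} is at most $13\eta$, with conditional probability tending to one.

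Let $o_\eta$ denote deterministic quantities, independent of $t$, which tend to zero with $\eta$. Since $F$ is uniformly continuous and $|S_t|\le1$, replacing $\mathbf 1_{S_t}$ by $\rho$ in the integral of $F(\cdot-X_t)$ costs $o_\eta$. Since $F$ has compact support, we obtain, with conditional probability tending to one,
\[
\Big|\int_{S_t}F(x-X_t)\xd x-\int F(x)\big(1-e^{-\mu_t*g(x+X_t)}\big)\xd x\Big|\le o_\eta.
\]
By the first limit, the second integral converges in conditional probability to $\int F(1-e^{-\psi_\theta^2*g})$. By \eqref{NNg}, this differs from $\int F(1-e^{-\psi_\theta^2})$ by $o_\eta$. We conclude by letting $\eta\to0$. \qed

\section{On the limits $\theta\to\theta_0$ and $\theta\to\omega^*$, proof of Theorem \ref{thm:ends}}\label{sec:ends}

\subsection{The limit $\theta\to\theta_0$}

Let $d\ge5$, let $T_0,M_0,N_0$ be the values of $T,M,N$ at $\phi_0$, and let $v_\omega$ be as in Proposition \ref{prop:zero}. Define
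\[
\Gamma(\omega)=\max_{T(v)\le T_0}V_\omega(v)-V_\omega(\phi_0)=V_\omega(v_\omega)-N_0+\omega M_0\ge0.
\]
This is a smooth function of $\omega>0$. As a maximum of affine functions it is convex, and
\begin{equation}\label{MN}
M(v_\omega)=M_0-\Gamma',\qquad N(v_\omega)=N_0+\Gamma-\omega\Gamma'.
\end{equation}
We compare it with
\[
\gamma(\omega)=\omega^2\int\phi_0\,(-\Delta+\omega)^{-1}\phi_0=\frac{\omega^2}{(2\pi)^d}\int\frac{|\hat f(\xi)|^2}{|\xi|^4(|\xi|^2+\omega)}\xd\xi .
\]
The function $f=f_0(\phi_0)$ is positive and belongs to $L^1\cap L^2$. So $\hat f$ is continuous with $\hat f(0)>0$, and as $\omega\downarrow0$,
\begin{equation}\label{gamma}
\gamma\sim C\omega^{3/2}\quad(d=5),\qquad\gamma\sim C\omega^2|\log\omega|\quad(d=6),\qquad\gamma\sim C\omega^2\quad(d\ge7).
\end{equation}
The same change of behavior between $d=6$ and $d=7$ was found in \cite{LR} for the mass of double-power solitons.

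\begin{lem}\label{lem:Gamma}
As $\omega\downarrow0$, the ratio $\Gamma/\gamma$ has a finite and positive limit.
\end{lem}

\begin{proof}
Let $\|e\|_\omega^2=\|e\|^2+\omega\int e^2$ and $k_\omega=-\omega\gamma^{-1/2}(-\Delta+\omega)^{-1}\phi_0$. Then $\|k_\omega\|_\omega=1$. For $e\in H^1_{\rm rad}$,
\[
(k_\omega,e)=-\omega\gamma^{-1/2}\int\phi_0e+O(\sqrt\omega).
\]
Hence $k_\omega$ has a weak limit $k$ in $\cH$. If $d\in\{5,6\}$, then $k=0$. If $d\ge7$, then $k$ is a multiple of $(-\Delta)^{-1}\phi_0$, with $\|k\|=1$. We show that $\Gamma/\gamma$ tends to
\[
c_*=\sup_{e\in\cZ}\Big\{1-\|e-k\|^2+\int f_0'(\phi_0)e^2\Big\}=\sup_{e\in\cZ}\big\{1-\|k\|^2+2(k,e)-Q(e)\big\}.
\]
By Lemma \ref{lem:coercive}, $c_*$ is finite, and $c_*=1$ for $d\in\{5,6\}$. For $d\ge7$, $k$ is not a multiple of $\phi_0$, because $\phi_0$ is not a multiple of $f$. So $k$ is not orthogonal to $\cZ$, and $c_*>0$.

Suppose that $e_\omega\in H^1_{\rm rad}$ is bounded in $\cH$ and that $T(\phi_0+\sqrt\gamma\,e_\omega)=T_0$, which means
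\begin{equation}\label{sphere}
2(\phi_0,e_\omega)+\sqrt\gamma\,\|e_\omega\|^2=0.
\end{equation}
Then \eqref{Taylor} gives
\begin{equation}\label{expand}
\frac{V_\omega(\phi_0+\sqrt\gamma\,e_\omega)-V_\omega(\phi_0)}\gamma=1-\|e_\omega-k_\omega\|_\omega^2+\int f_0'(\phi_0)e_\omega^2+o(1).
\end{equation}

For the upper bound, take $e_\omega=(v_\omega-\phi_0)/\sqrt\gamma$. By \eqref{strict} and the Cauchy--Schwarz inequality,
\[
0\le\Gamma/\gamma\le-\min\{c,1\}\|e_\omega\|_\omega^2+2\|e_\omega\|_\omega,
\]
so $e_\omega$ is bounded. By \eqref{sphere}, its weak limit points lie in $\cZ$. The integral in \eqref{expand} is weakly continuous on $\cH$, and the norm is weakly lower semi-continuous. Thus $\limsup\Gamma/\gamma\le c_*$.

For the lower bound, take $e\in\cZ$ with $e-k\in H^1$. Such functions are dense in $\cZ$, because $\phi_0\in H^1$. Let $e_\omega=k_\omega+e-k+s_\omega\phi_0$. Since $(\phi_0,k_\omega-k)\to0$, we can choose $s_\omega\to0$ so that \eqref{sphere} holds. Then $e_\omega\rightharpoonup e$ and $\|e_\omega-k_\omega\|_\omega\to\|e-k\|$. By \eqref{expand}, $\liminf\Gamma/\gamma\ge c_*$.
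\end{proof}

Let $j=3/2$ if $d=5$, and $j=2$ if $d\ge6$. By Lemma \ref{lem:Gamma} and \eqref{gamma}, $\Gamma(l\omega)/\Gamma(\omega)\to l^j$ for every $l>0$. Since $\Gamma$ is convex, this implies $\omega\Gamma'\sim j\Gamma$. For $\theta=\vartheta(\omega)$, formula \eqref{MN} now gives
\[
\theta-\theta_0=\frac{N(v_\omega)}{M(v_\omega)}-\frac{N_0}{M_0}\sim\frac{j\theta_0}{M_0}\,\frac\Gamma\omega,\qquad
\frac{I(\theta)}{\nu\,\theta^{1/\alpha}}-1=\Big(\frac{N_0}{N(v_\omega)}\Big)^{1/\alpha}-1\sim\frac{j-1}{\alpha N_0}\,\Gamma .
\]
In the second relation we used that $T/N^{1/\alpha}$ is invariant under dilations. Eliminating $\omega$ with the help of \eqref{gamma} proves the first part of Theorem \ref{thm:ends}.

\subsection{The limit $\theta\to\omega^*$}

Let $G=G_2$. As in \cite{LR,BLR}, the profile becomes flat on a ball. Only the energy is needed here, and we compute it by the Modica--Mortola argument \cite{Mo}.

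We have $yG'/G=2y/(e^y-1)$. So $G(y)/y$ has a unique maximum, at $y_*$, and this maximum is non-degenerate. Put $s_*=\sqrt{y_*}$. On $[0,\infty)$, the function $J(s)=\omega^*s^2-G(s^2)\ge0$ vanishes only at $0$ and $s_*$, and both zeros are double.

For the lower bound, note that $\int J(\psi_\theta)=\omega^*-\theta\to0$. For each $\delta>0$ we have $J(s)\ge c_\delta s^2$ when $s\ge0$ and $|s-s_*|\ge\delta$. So the mass of $\psi_\theta$ concentrates on $\{|\psi_\theta-s_*|<\delta\}$. Hence $\liminf|\{\psi_\theta>s\}|\ge1/y_*$ for $0<s<s_*$. These level sets are balls. By the Cauchy--Schwarz inequality, the coarea formula and Fatou's lemma,
\[
\sqrt{(\omega^*-\theta)I(\theta)}\ge\int\sqrt{J(\psi_\theta)}\,|\nabla\psi_\theta|\ge\int_0^{s_*}\sqrt{J(s)}\,\operatorname{Per}\{\psi_\theta>s\}\xd s\ge\sigma P-o(1).
\]

For the upper bound, let $U'=-\sqrt{J(U)}$ with $U(0)=s_*/2$. The function $U$ tends exponentially to $s_*$ at $-\infty$ and to $0$ at $+\infty$. For small $l>0$, let $\psi(x)=U((|x|-R_l)/l)$, with $R_l$ chosen so that $M(\psi)=1$. As $l\to0$, $R_l$ tends to the radius of the ball of volume $1/y_*$, and
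\[
\omega^*-N(\psi)=\int J(\psi)\sim\sigma Pl,\qquad T(\psi)=l^{-2}\int J(\psi)\sim\sigma P/l.
\]
By continuity in $l$, $N(\psi)$ takes every value $\theta$ close to $\omega^*$. Thus $(\omega^*-\theta)I(\theta)\le(\sigma P)^2+o(1)$. \qed

\section{On the convexity of the rate function, proof of Theorem \ref{thm:convex}}\label{sec:convex}

Let $G=G_1$, so that $h'>0$ and $p>0$. Fix $0<\omega<1$. We regard $h$ and $p$ as functions of $r=|x|$, by evaluating them at $\phi^2$. Both $h$ and $1/p$ are then strictly decreasing.

\begin{lem}\label{lem:zeta}
The function $\zeta=(\omega w-\frac12x\cdot\nabla\phi)/\phi$ is non-decreasing in $r$ and is not constant.
\end{lem}

\begin{proof}
Let $\pi$ be the measure $ph\phi^2\,\mathrm dx$. By \eqref{Lid} we have $\cL(\phi\zeta)=-h\phi$, that is,
\begin{equation}\label{zeta}
\nabla\cdot(\phi^2\nabla\zeta)=ph\phi^2\Big(\frac1p-\zeta\Big).
\end{equation}
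In particular $\zeta$ is not constant. We also have $Q(\phi\eta)=\int\phi^2|\nabla\eta|^2-\int\eta^2\xd\pi$ when $\phi\eta\in H^1$. Now $Q(\phi)<0$, and by \eqref{Morse} the form $Q$ is not negative definite on any plane. So $Q\ge0$ on the $Q$-orthogonal complement of $\phi$, which means that
\begin{equation}\label{Poinc}
\int\phi^2|\nabla\eta|^2\ge\min_{c\in\R}\int(\eta-c)^2\xd\pi .
\end{equation}

Suppose that $\zeta'<0$ on a maximal interval $(r_1,r_2)$, with $0\le r_1<r_2\le\infty$. Let $\Omega=\{r_1<|x|<r_2\}$, and let $c$ be the $\pi$-average of $\zeta$ on $\Omega$. Multiply \eqref{zeta} by $\zeta-c$ and integrate over $\Omega$. There is no boundary term at a finite endpoint, where $\zeta'=0$. There is none at infinity either, because $\phi\zeta\in H^2$ and $\phi'/\phi$ is bounded. We obtain
\[
\int_\Omega\phi^2|\nabla\zeta|^2=\int_\Omega(\zeta-c)^2\xd\pi-\int_\Omega\frac{\zeta-c}p\xd\pi<\int_\Omega(\zeta-c)^2\xd\pi,
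\]
since $\zeta$ and $1/p$ are both strictly decreasing on $\Omega$. This contradicts \eqref{Poinc} for the continuous function $\eta$ which equals $\zeta$ on $\Omega$ and is locally constant outside.
\end{proof}

Let $\mathcal E(\theta)=\theta I'(\theta)/I(\theta)$. For $\theta=\vartheta(\omega)$, formulas \eqref{dT} and \eqref{Iprime} give
\[
\mathcal E(\theta)=\frac{d-2}d+\frac{\omega M}T.
\]
We have $2\int\phi^2\zeta=\omega M'+\frac d2M$ and $2\int f\phi\zeta=\omega T'+\frac{d-2}2T$. Therefore
\[
\frac{\mathrm d}{\mathrm d\omega}\frac T{\omega M}=\frac2{\omega^2M}\int\phi^2\zeta\,\Big(h-\omega-\frac TM\Big).
\]
The last factor is strictly decreasing in $r$, and its integral against $\phi^2$ vanishes. By Lemma \ref{lem:zeta} the right side is negative. Thus $\mathcal E'>0$ on $(\theta_0,1)$, which is the first assertion of the theorem. Since
\[
\theta^2I''/I=\theta\mathcal E'+\mathcal E(\mathcal E-1),
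\]
we have $I''>0$ on the interval $\{\mathcal E\ge1\}$. Note that $\mathcal E=(d-2)/d<1$ on $(0,\theta_0]$.

If $d=2$, Proposition \ref{prop:h} c) gives $T+\omega M=\int h\phi^2<2N(\phi)=2\omega M$. So $\mathcal E>1$ on $(0,1)$, and $I$ is strictly convex. Also $I(\theta)/\theta$ is strictly increasing, and the infimum $\lambda_c$ is not attained.

In all dimensions $I(\theta)\to\infty$ as $\theta\to1$. Otherwise a weak limit of $\psi_\theta$ would satisfy $N=1\ge M$, whereas $G(y)<y$ for $y>0$.

If $d\ge3$, we also have $I(\theta)/\theta\to\infty$ as $\theta\to0$. Indeed, for functions of mass one the Gagliardo--Nirenberg and Sobolev inequalities give $N\le CT^{3/2}$ if $d=3$, and $N\le CT^\alpha$ if $d\ge4$. So $\lambda_c$ is attained, necessarily at the only point where $\mathcal E=1$.

The functional in \eqref{pen} equals $\lambda+T-\lambda N$. Its minimizers are the minimizers of \eqref{I} for those $\theta\in(0,1)$ which minimize $I(\theta)-\lambda\theta$. This function tends to $0$ as $\theta\to0$, since $T$ can be made arbitrarily small at mass one. There are three cases.
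\begin{itemize}
\item If $\lambda<\lambda_c$, it is positive and has no minimum.
\item If $\lambda=\lambda_c$, it has no minimum for $d=2$, and exactly one for $d\ge3$, at the point where $\mathcal E=1$.
\item If $\lambda>\lambda_c$, it has a negative minimum. At any minimum point $I'=\lambda$ and $I<\lambda\theta$, so $\mathcal E>1$. Since $I'$ is strictly increasing on $\{\mathcal E\ge1\}$, this point is unique.
\end{itemize}
Whenever the minimum point exists it is larger than $\theta_0$, and Theorem \ref{thm:unique} completes the proof. \qed

\section*{Disclosure of tools}

This paper was written by a language model. No proof relies on numerical computation.

\end{document}
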